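\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\renewcommand{\emptyset}{\varnothing}
\DeclareMathOperator{\Poi}{Poi}

\title{The critical frog model on trees has mode-coupling exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Poisson frog model on the $d$-ary tree at its critical density, we prove that the root is visited after time $t$ with probability about $t^{-a}$, where $a=0.395\ldots$ solves $2\Gamma(1-a)^2=\Gamma(1-2a)$. At distance $\epsilon$ above the critical density, the root goes unvisited for a time of about $\epsilon^{-1/2-1/(2a)}$ before visits resume. Both exponents hold up to errors that vanish as $d\to\infty$.
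\end{abstract}

\maketitle

\section{Introduction}

Let $\TT_d$ be the infinite rooted tree in which every vertex has $d$ children. The \emph{frog model} on $\TT_d$ starts with one particle awake at the root and independent $\Poi(\mu)$ numbers of particles asleep at the other vertices. The particles are called frogs. Once awake, they perform independent simple random walks in discrete time, and they wake all frogs at the vertices they visit. The process is \emph{recurrent} if the root is visited infinitely often and \emph{transient} otherwise.

After treating the model with one frog per site \cite{HJJ17}, Hoffman, Johnson, and Junge proved that there is a critical density $\mu_c=\mu_c(d)$, below which the process is almost surely transient and above which it is almost surely recurrent \cite[Theorem~1]{HJJ16}. Johnson and Junge showed that $.24d\leq\mu_c\leq2.28d$ for large $d$ \cite{JJ16}, and Michelen and Rosenberg extended the phase transition to nonamenable trees of bounded degree \cite{MR20}. The time evolution has been studied far from $\mu_c$. When $\mu\geq5d^2$, the root is visited at a linear rate \cite{HJJ19a}. Finite trees are covered quickly when $\mu$ is a large multiple of $d^2$ and slowly when $\mu\leq d/100$ \cite{Her18,HJJ19b}. In \cite{HJJ19b}, the behavior at criticality is singled out as an open problem, on both finite and infinite trees.

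We determine this behavior on the infinite tree when $d$ is large. Define $a\in(0,1/2)$ and $\gamma$ by
\[
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac12,\qquad \gamma=\frac1{2a}+\frac12,
\]
so that $a=0.3952\ldots$ and $\gamma=1.7649\ldots$.

\begin{thm}\label{thm:critical}
Fix $\zeta>0$, let $d$ be sufficiently large, and let $\mu=\mu_c(d)$. Then the frog model is almost surely transient, and for all sufficiently large $t$,
\[
t^{-a-\zeta}\leq\P[\text{the root is visited after time $t$}]\leq t^{-a+\zeta}.
\]
\end{thm}

Slightly above $\mu_c$, the root is visited infinitely often. Our second theorem shows that the first few visits are followed by a long silence, and it gives the length of the silence.

\begin{thm}\label{thm:super}
Fix $\zeta\in(0,1)$, let $d$ be sufficiently large, and let $\mu=\mu_c(d)+\epsilon$. Then
\begin{gather*}
\lim_{s\to\infty}\limsup_{\epsilon\downarrow0}\P\bigl[\text{the root is visited during $[s,\epsilon^{-\gamma+\zeta}]$}\bigr]=0,\\
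\liminf_{\epsilon\downarrow0}\P\bigl[\text{the root is visited during $[\epsilon^{-\gamma+\zeta},\epsilon^{-\gamma-\zeta}]$}\bigr]>0.
\end{gather*}
\end{thm}

These are not the exponents of a critical branching process, whose total size has tail $t^{-1/2}$. They come instead from the mode-coupling theory of the glass transition \cite{Got09}. That theory predicts relaxation to a plateau like $t^{-a}$, departure from it like $t^b$, and a relaxation time with exponent $\frac1{2a}+\frac1{2b}$, where
\[
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}
\]
is a parameter of the system. For the frog model the parameter is $1/2$ in the limit, and $b=1$. Physicists have found the same scenario in facilitated spin models on trees \cite{SBT05,PR25}. We know of no earlier prediction of it for the frog model.

Several questions remain. We expect that for each fixed $d$ the exponents exist exactly and vary with $d$, but we only confine them to small intervals, and we say nothing about small $d$. We also expect that the limit in the second part of Theorem~\ref{thm:super} is $1$. Finally, it would be interesting to find the cover time of a finite tree at $\mu_c$.

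\subsection*{Ideas of the proof}
As in \cite{HJJ17,HJJ16,JJ16}, we regard the subtrees below a vertex as black boxes that return frogs to it. Those papers discard frogs to simplify the recursion. We cannot, since this would move the critical point.

Let $\pi$ be the intensity of the times at which a critical subtree returns its frogs. A return is late only if it was delayed further down the tree, and to first order the delay comes from a single subtree. At the critical point, such delays are passed up the tree with neither gain nor loss. The effects of two delayed subtrees must therefore cancel. Two subtrees can act \emph{in series}, when a frog from one activates the other and the delays add. They can also act \emph{in parallel}, when either would do and the smaller delay counts. For large $d$, the second arrangement has half the weight of the first. This gives
\begin{equation}\label{eq:heuristic}
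\iint\Bigl(\ind{r+s>t}-\ind{r>t}-\ind{s>t}+\tfrac12\ind{r\wedge s>t}\Bigr)\,\pi(dr)\,\pi(ds)\approx0,
\end{equation}
which is the mode-coupling equation. It is solved by $\pi(t,\infty)=t^{-a}$.

The difficulty is that the first-order terms are much larger than those in \eqref{eq:heuristic}, so they must cancel exactly although $\mu_c$ is not known exactly. We measure the delay in a subtree by its effect $N$ levels higher, with all other frogs moving instantaneously. The first-order terms then telescope in $N$. Criticality is used only to show that the weights of the levels have an infinite sum and do not grow exponentially.

\section{A comparison with power laws}\label{sec:power}

For $\beta>-1/2$, let $G(\beta)=\Gamma(1+\beta)^2/\Gamma(1+2\beta)$. Since $\Gamma'/\Gamma$ is increasing, $G$ increases on $(-1/2,0]$ and decreases on $[0,\infty)$. It equals $1/2$ at $-a$ and at $1$. For a measure $\pi$ on $(0,\infty)$, write $\pi^2\{\cdots\}$ for the $\pi\otimes\pi$ measure of a set of pairs $(r,s)$, and let
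\[
I_\rho(\pi,t)=\frac1{\rho t}\int_{(1-\rho)t}^t\pi^2\{r,s\leq t'<r+s\}\,dt'.
\]
For the rest of the paper, fix $0<\alpha_1<a<\alpha_2<1/2$ and $0<\beta_1<1<\beta_2$.

\begin{lemma}\label{lem:power}
There exist $\rho\in(0,1/2)$ and $c_0>0$ such that the following hold for all $\pi$ and all $h,t>0$.
\begin{enumerate}[(i)]
\item If $\pi(s,t]\geq h((t/s)^{\alpha_2}-1)$ for $\rho t\leq s<t$, then $\pi^2\{\rho t<r,s\leq t<r+s\}\geq(\frac12+c_0)h^2$.
\item If $\pi(s,t]\leq h((t/s)^{\alpha_1}-1)$ for $s<t$, then $I_\rho(\pi,t)\leq(\frac12-c_0)h^2$.
\item If $\pi(0,s]\leq h((s/t)^{\beta_2}+c_0)$ for $s<t$, then $\pi^2\{r+s\leq t\}\leq(\frac12-c_0)h^2$.
\item If $\pi(0,s]\geq h((s/t)^{\beta_1}-c_0)$ for $s<t$, then $\pi^2\{r+s\leq(1-\rho)t\}\geq(\frac12+c_0)h^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $h=t=1$. In (ii), bound $I_\rho$ by the integral over $(0,1]^2$ of
\[
\min\bigl(1,(r\wedge s)/\rho\bigr)\ind{r+s>1-\rho}.
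\]
In each part we now integrate a function that is monotone in $r$ and $s$, so we may assume equality in the hypothesis. As $\rho,c_0\to0$, the four quantities converge to
\[
\int_0^1\bigl((1-s)^{-\alpha}-1\bigr)\alpha s^{-\alpha-1}\,ds=1-G(-\alpha)
\quad\text{or}\quad
\int_0^1(1-s)^\beta\beta s^{\beta-1}\,ds=G(\beta),
\]
with the appropriate exponent. For (ii), note that the pairs with $r+s\leq1$ contribute $O(\rho^{1-\alpha_1})$. Each limit lies strictly on the required side of $1/2$.
\end{proof}

\section{The frog model seen from one vertex}\label{sec:star}

From now on $d$ is large and $L=\lceil(\log d)^{3/2}\rceil$. We write $c,K$ for positive constants that do not depend on $d$, and $c_d,K_d$ for constants that may. The letter $\delta$ denotes any quantity at most $d^{-c}$. A quantity is \emph{negligible} if it is smaller than every power of $d$. Thus $e^{\sqrt L}=d^{o(1)}$, while $e^{-L}$ is negligible. These conventions are uniform in all parameters other than $d$ and those fixed in Section~\ref{sec:power}. We assume that $q=\mu/(d+1)$ lies in $[0.3,0.4]$.

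\subsection{Boxes}
The \emph{branch} at a nonroot vertex $v$ consists of $v$ and its descendants, with the parent of $v$ acting as a sink that absorbs frogs. The frogs sleeping at $v$ are its \emph{natives}. We supply the branch with an infinite list of further frogs at $v$, called \emph{entrants}.

A \emph{chain} is a sequence of frogs, each followed from its starting point until it lands on the starting point of the next. Its \emph{duration} is its total number of steps. Let $T(j,f)$ be the least duration of a chain that begins with a native or with entrant $j$, uses no other entrant, and ends with frog $f$ reaching the sink. This is the time at which $f$ is absorbed if entrant $j$ alone starts the process.

Given a \emph{horizon} $t\leq\infty$, let $\Ee_j$ be the set of $f$ for which $T(j,f)$ is finite and at most $t$. We call these sets, with their times, the \emph{box} of the branch. Define
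\[
F(m)=|\Ee_1\cup\dots\cup\Ee_m|,\qquad Y=\sup_{m\geq0}\bigl(F(m)-m/10\bigr),\qquad\lambda_t(\mu)=\E F(1).
\]
The box is \emph{simple} if $\Ee_j$ and its times are the same for all $j\leq L$.

\begin{fact}\label{fact:exch}
The entrants are exchangeable, and exchanging entrants $1$ and $j$ changes $Y$ by at most $j/10$. If $\E F(1)\leq K$, then $\P[\text{not simple}]\leq KL/d$ and $\P[Y>F(1)]\leq K/d$.
\end{fact}
\begin{proof}
The first claim holds because $m$ entrants after the exchange are among the first $m\vee j$ before it. The paths of the natives form a Poisson process, and an entrant is one more point. Consider the expected number of $f\in\Ee_1$ for which entrant $1$ is strictly faster than every native. By the Mecke formula \cite[Theorem~4.1]{LP17}, $\mu$ times this is the expected number of $f$ absorbed within the horizon that have a unique fastest native. That is at most $\E F(1)$. This bounds the probability of not being simple, and it gives $\E|\Ee_2\setminus\Ee_1|\leq K/d$. The last claim follows from the maximal inequality for averages of the exchangeable sequence $(|\Ee_j\setminus\Ee_1|)_{j\geq2}$.
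\end{proof}

Call a box \emph{admissible} if $\E F(1)\leq\lambda_*$ and $\E e^Y\leq K_*$. The constant $\lambda_*$ is chosen after Lemma~\ref{lem:criterion}, and $K_*$ is chosen in terms of it in Lemma~\ref{lem:star}.

\subsection{Stars}
Ignoring time, the process at a vertex $v$ can be run as follows. Each frog at $v$, starting with the natives and entrants, is sent in one of the $d+1$ directions uniformly at random. The $j$th frog sent to a child is the $j$th entrant of that child's box. It \emph{releases} the members of $\Ee_j$ not yet released, which return to $v$ and count as new frogs. We call this system a \emph{star}. Its law does not depend on the order in which frogs are sent, and in any order the successive directions are i.i.d.\ and independent of the boxes.

One direction may be a sink. The number of frogs sent to it when there are $m$ entrants is the \emph{output} $F'(m)$, and we set $Y'=\sup_{m\geq0}(F'(m)-m/10)$. Without a sink we set $Y'=0$. If the sink is the parent and the children have horizon $t$, the output lies between the boxes at $v$ with horizons $t+1$ and $\infty$.

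We allow up to four \emph{special} directions, on whose boxes we condition. A special direction may also release some frogs at the start, and these count towards its $Y$. Let $Y^*$ be the largest $Y$ of a special direction. The remaining directions lead to \emph{ordinary} children, which have i.i.d.\ admissible boxes with $\E F(1)=\lambda$. Let $M$ be the largest number of frogs sent in one direction, using at most $L^2$ entrants. The \emph{base} is the part of the star generated by the natives when only simple ordinary children release frogs.

\begin{lemma}\label{lem:star}
\begin{enumerate}[(a)]
\item There is a random variable $R$ with $\E e^R\leq Kd$ and $M,Y'\leq R+K(Y^*+L^2)/d$. If no direction is special, then $\E e^{Y'}\leq K_*$.
\item Let $\Lambda$ be the positive solution of $\Lambda=q+\lambda(1-e^{-\Lambda})$, and suppose $Y^*\leq L^2$. Except with negligible probability, the base and the star with at most $L^2$ entrants each have $(\Lambda+O(\delta))d$ frogs.
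\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta$ be the number of natives. At any stage, the number of frogs released is at most $\sum_iY_i$ plus a tenth of the number sent. So with $m$ entrants there are at most $2(m+\eta+\sum_iY_i)$ frogs. If $C_i(n)$ counts direction $i$ among the first $n$ choices, then $e^{2C_i(n)-10n/d}$ is a supermartingale. Hence $R_i'=\sup_n(C_i(n)-5n/d)$ satisfies $\P[R_i'>x]\leq e^{-2x}$. Direction $i$ receives at most $R_i+10(m+4Y^*)/d$ frogs, where
\[
R_i=R_i'+\frac{10}d\Bigl(\eta+\sum_{\text{ordinary }k}Y_k\Bigr).
\]
Fact~\ref{fact:exch} and the Cauchy--Schwarz inequality give $\E Y\leq\lambda_*+1$ for ordinary children. Thus, once $d$ is large in terms of $K_*$, the moment $\E e^{R_i}$ is bounded by a constant depending only on $\lambda_*$. We take $K_*$ to be this constant. Then (a) holds with $R=\max_iR_i$.

For (b), discard a negligible event so that $M\leq L$, every ordinary child has $Y\leq L$, and at most $L^2$ of them are not simple. We may also assume that $\eta=qd+O(d^{2/3})$ and $\sum_iF_i(1)=\lambda d+O(d^{2/3})$. After $n$ frogs have been sent, the number that have appeared is
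\[
\eta+\sum_{\text{ordinary }i}F_i(1)\ind{i\text{ has been entered}}+O(L^4).
\]
By the bounded differences inequality, except with negligible probability this equals $d(q+\lambda(1-e^{-n/d}))+O(d^{2/3})$ for all $n\leq Kd$. The process stops when it first equals $n$. The function $q+\lambda(1-e^{-x})-x$ is concave and at least $0.3$ at zero, so its absolute value is at least $c|x-\Lambda|$. This proves (b).
\end{proof}

By (b), the numbers of frogs sent in a few given directions are within $\delta$ in total variation of independent $\Poi(\Lambda)$ variables. With (a), it follows that $\E F'(1)=\Lambda+O(\delta)$ when no direction is special.

\subsection{The critical point}
We first need to know that large boxes force recurrence. The bootstrap used here is in the spirit of \cite{JJ16,MR20}.

\begin{lemma}\label{lem:criterion}
There is a constant $\xi_0>0$ such that if $\P[F(1)=0]\leq\xi_0$ at horizon $\infty$, then the frog model on $\TT_d$ is recurrent.
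\end{lemma}
\begin{proof}
A \emph{pioneer} for a branch is a frog that enters it and never leaves. Start a branch with a pioneer, and let only those frogs move that never reach the sink. Call this the internal process. Let $W=\sum_wd^{-l(w)}$, summed over its visited sites, where $l(w)$ is the distance to the top. The frogs that do reach the sink form an independent Poisson process, with mean $\mu d^{-l(w)-1}$ at $w$. Hence
\begin{equation}\label{eq:noexit}
\P[F(1)=0]=(1-1/d)\,\E e^{-\mu W/d}.
\end{equation}

Let $\xi$ be the probability that a given child $x$ of the top gets no pioneer when the internal process is run without the frogs born in the branch at $x$. A pioneer for $x$ starts a fresh copy of the internal process. So the number of visited vertices on a fixed ray dominates a geometric variable with parameter $\xi$. As $W$ is the average of this number over rays, Jensen's inequality gives
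\[
\psi:=\E e^{-sW}\leq\frac\xi{\xi+s},\qquad\text{where }s=\frac{\mu(d-1)}{d^3}.
\]

A frog at the top becomes a pioneer for $x$ without visiting the sink with probability $(d-1)/d^2$. Thus each sibling of $x$ that has a pioneer fails to supply one to $x$ with probability at most $\psi$, independently of the others. Unless it goes to $x$, the original pioneer serves one sibling. The natives serve each of the other $d-2$ independently with probability at least $1/4$. Therefore
\begin{equation}\label{eq:xi}
\xi\leq\psi\,e^{-(d-2)(1-\psi)/4}.
\end{equation}
If $\xi_0$ is small, then by \eqref{eq:noexit}, $W$ is large with probability at least $1/2$. So $d(1-\psi)$ is large, and \eqref{eq:xi} gives $\xi+s<1/200$. If $\xi>0$, then \eqref{eq:xi} also gives $\xi+s\leq e^{-1/(20(\xi+s))}$, which is false in this range. Hence $\xi=0$. The initial frog is eventually a pioneer for some child of the root. That whole branch is visited, and infinitely many of its frogs reach the root.
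\end{proof}

Fix $\lambda_*\geq2$ with $2e^{1-\lambda_*}\leq\xi_0$.

\begin{lemma}\label{lem:location}
At $\mu=\mu_c$, the box with horizon $\infty$ is admissible, $q=1/e+O(\delta)$, and $\lambda_\infty=1+O(\delta)$. The number of visits to the root of $\TT_d$ has an exponential tail. If $\mu>\mu_c$, then $\lambda_\infty(\mu)>\lambda_*$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:star}(a) and induction on $t$, the box with horizon $t$ is admissible as long as $\lambda_t\leq\lambda_*$. If $\lambda_t\leq\lambda_*<\lambda_{t+1}$, then the star with horizon $t$ has $\Lambda\geq\lambda_*-\delta$. Its output vanishes with probability at most $\xi_0$, so the model is recurrent.

If instead $\lambda_\infty\leq\lambda_*$, then the box with horizon $\infty$ is admissible by monotone convergence. Viewing the root as a star shows that it is visited at most $2(1+\sum_iY_i)$ times. Thus $\mu_c$ is the supremum of the densities with $\lambda_\infty\leq\lambda_*$, provided that this lies in our range of $q$. The supremum is attained because each $\lambda_t$ is continuous in $\mu$.

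When $\lambda_\infty\leq\lambda_*$, the box equals the output of its star. So $\lambda_\infty=\Lambda+O(\delta)$, that is,
\begin{equation}\label{eq:fixed}
q=\lambda_\infty e^{-\lambda_\infty}+O(\delta).
\end{equation}
This is impossible for $q>1/e+K\delta$. On the other hand, $\Lambda=1$ when $(q,\lambda)=(1/e,1)$. So if $q<1/e-K\delta$, then $\lambda_t\leq1$ implies $\lambda_{t+1}\leq1$. Hence $q=1/e+O(\delta)$ at $\mu_c$, and \eqref{eq:fixed} gives $\lambda_\infty=1+O(\delta)$.
\end{proof}

\subsection{Cascades}
Assume now that $q=1/e+O(\delta)$ and $\lambda\leq1.1$. Call a child \emph{early} if a native is sent to it. The \emph{cascade} of a frog contains the frog itself. If the frog is sent to a simple ordinary child that is not early, it also contains the cascades of all frogs in that child's set $\Ee_1$.

The \emph{sources} are the first $L^2$ entrants, together with all frogs that a special direction or a nonsimple child could release at the start or in response to its first $L$ entrants. Reveal the cascades of the sources one frog at a time. A step is \emph{singular} if it goes to the sink, to a special direction, or to a nonsimple child. It is also singular if it is a \emph{collision}, meaning that it goes to a child that is not early and has already received one of these steps.

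The star is \emph{tame} if the following hold:
\begin{itemize}
\item[--] $Y^*\leq L^2$ and $M,Y'\leq L$;
\item[--] every ordinary child has $Y\leq L$, and at most $L^2$ of them are not simple;
\item[--] the cascade of every frog has at most $L^4$ members.
\end{itemize}

\begin{lemma}\label{lem:tame}
Condition on the special boxes.
\begin{enumerate}[(a)]
\item For $k\leq3$, the probability that the star is tame and has at least $k$ singular steps is at most $d^{-k+o(1)}$.
\item $\E[e^{10\sqrt M+\sqrt{Y'}};\text{not tame}]$ is at most a negligible multiple of $e^{\sqrt{Y^*}}$.
\item Suppose that $Y^*\leq L^2$ and the parent direction is special. Fix a source, and fix another direction $x$ that is special or the sink. With probability at least $c/d$, the star is tame, the base enters $x$ but not the parent, the source is sent to the parent, and no other step is singular.
\end{enumerate}
\end{lemma}
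\begin{proof}
In a tame star we reveal $d^{o(1)}$ steps, each singular with conditional probability at most $d^{-1+o(1)}$. This proves (a).

If $Y^*>L^2$, then (b) follows from Lemma~\ref{lem:star}(a). Otherwise, by the Cauchy--Schwarz inequality, it is enough that the star is tame except with negligible probability. Only the last condition is new. Outside a negligible event, the sizes $F(1)$ of the ordinary children that are not early sum to at most $(e^{-q}\lambda+\delta)d\leq0.8d$. A cascade is then dominated by a branching process whose offspring number has mean at most $0.8$ and is bounded by $2L$. By Azuma's inequality, its size exceeds $L^4$ with probability at most $e^{-cL^2}$.

For (c), condition on the direction of the source. The required behavior of the base has probability at least $c$ by Lemma~\ref{lem:star}(b), and the other requirements fail with probability $O(\delta)$.
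\end{proof}

Seen from $v$, a chain is a sequence of frogs of the star, each released by the one before it in an \emph{excursion}. If a chain enters an early simple child, we can discard everything before that point and begin with a native sent to that child. This does not increase its duration. So we need only consider \emph{reduced} chains, which repeat no frog and in which only an initial native can enter an early simple child. After a source, a reduced chain stays in the cascade of that source until it steps to the sink, a special direction, or a nonsimple child. Two cascades can meet only through a collision. This gives the following.

\begin{fact}\label{fact:reduced}
In a tame star, a reduced chain has at most $d^{o(1)}$ excursions. If $k\leq2$ distinct sources each lie on a reduced chain that ends with a step to the sink or to a special direction, then there are at least $k$ singular steps.
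\end{fact}

\section{A conservation law for delays}\label{sec:law}

\subsection{Defects}
Let $\mu=\mu_c+\epsilon$, where $\epsilon\geq0$ is small depending on $d$. Color the sleeping frogs black with density $\mu_c$ and red with density $\epsilon$. Entrants count as black. Set $T^0(j,f)=0$ if a chain of black frogs qualifies in the definition of $T(j,f)$, and set $T^0(j,f)=\infty$ otherwise. Chains and excursions of the first kind are called \emph{ideal}. Thus $T^0$ describes a process that is exactly critical and takes no time.

Let $\pi_-$ and $\pi_+$ be the intensity measures of the finite times $T(1,f)$, over the frogs with $T^0(1,f)=0$ and $T^0(1,f)=\infty$ respectively. Our goal is to estimate
\[
u_-(s)=\pi_-(s,\infty)\qquad\text{and}\qquad u_+(s)=\pi_+(0,s].
\]
The function $u_-$ decreases as $\epsilon$ grows, and $u_-(s)\to0$ as $s\to\infty$. For fixed $s$, we have $u_+(s)=O(\epsilon)$, and $u_-(s)$ is continuous at $\epsilon=0$.

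Fix a finite horizon $t$ with $u_+(t)\leq1/20$. We enlarge each box to
\[
\Ee_j=\{f:T^0(j,f)=0\text{ or }T(j,f)\leq t\},
\]
and we replace times greater than $t$ by $t+1$. A simple box must now also have $T^0(j,\cdot)$ the same for all $j\leq L$. Fact~\ref{fact:exch} still holds, by applying the Mecke formula to the black natives once for $T$ and once for $T^0$. The enlarged box has $\E F(1)\leq1.1$, and it is admissible by Lemma~\ref{lem:star}(a) and induction on the horizon. In Section~\ref{sec:star}, early children and the base now refer to black natives, and the base uses only ideal excursions. With this reading, all results there apply, and the base has $\Lambda=1+O(\delta)$.

Throughout this section, $h_->0$, $h_+\geq0$, and $\beta\in(0,2]$ are any numbers such that
\begin{equation}\label{eq:profile}
u_-(s)\leq\bar u(s):=h_-(t/s)^\beta\quad\text{for }0<s\leq t,\qquad h_+\geq u_+(t)\vee\epsilon^{3/4}.
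\end{equation}
Note that $\bar u(s)\geq1/2$ for $s\leq1$. We call entrant $j$ \emph{$s$-slow} if some $f$ has $T^0(j,f)=0$ and $T(j,f)>s$. We call it \emph{enhanced} if some $f$ has $T^0(j,f)=\infty$ and $T(j,f)\leq t$. The next lemma says that these events do not come mainly from unusual boxes.

\begin{lemma}\label{lem:defect}
For $0<s\leq t$,
\[
\E\bigl[e^{\sqrt Y};\text{entrant $1$ is $s$-slow}\bigr]\leq d^{o(1)}\bar u(s),\qquad
\P[\text{entrant $1$ is $s$-slow, box not simple}]\leq\delta\bar u(s).
\]
The same bounds hold for an enhanced entrant, with $h_+$ in place of $\bar u(s)$. Also, $u_+(t+1)\leq K_dh_+$.
\end{lemma}
\begin{proof}
We may assume $s\geq1$. Let $U(s)$ be the expectation on the left, and let $A=\sup_{s\leq t}U(s)/\bar u(s)$, which is finite. If entrant $1$ is $s$-slow, take a reduced ideal chain to the late frog, and suppose it has $n$ excursions. One of them, in a child $x$ say, takes longer than $s/3n$. So one of the first $M$ entrants of $x$ is $(s/3n)$-slow. Make $x$ special.

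If the star is tame, then $n\leq d^{o(1)}$, and there is a singular step by Fact~\ref{fact:reduced}. Sum over $x$ and over the first $L$ entrants of $x$. By Lemma~\ref{lem:tame}(a), this case contributes at most
\[
d\cdot L\cdot\bar u\bigl(s/d^{o(1)}\bigr)\cdot d^{-1+o(1)}=d^{o(1)}\bar u(s).
\]
If the star is not tame, we use $n\leq(d+1)M$. By Lemma~\ref{lem:tame}(b) and Fact~\ref{fact:exch}, this case contributes at most a negligible multiple of
\[
d\sum_{m\geq1}m\,e^{-10\sqrt m}e^{\sqrt m}\,U\Bigl(\frac s{3(d+1)m}\Bigr)\leq Kd^3A\,\bar u(s).
\]
Hence $A\leq d^{o(1)}+A/2$, which is the first bound.

If the box is not simple, then one of its first $L$ entrants starts a reduced chain to the sink. This entrant and the frog released by $x$ are distinct sources. A tame star then has two singular steps, and the same sums give the second bound with $\delta=d^{-1+o(1)}$.

If entrant $1$ is enhanced, take a reduced chain of duration at most $t$ to the extra frog. It begins with a red native or contains an excursion that is not ideal. The first case contributes at most $K_d\epsilon\leq\delta h_+$. In the second, an entrant of some child is enhanced, and we argue as before. The same dichotomy holds for chains of duration $t+1$, whose excursions last at most $t$. Counting the extra frogs, of which there are at most $Y'+1$, gives the last claim.
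\end{proof}

In particular, boxes that are not simple or have $Y>L^2$ carry at most $\delta\bar u(s)$ of the mass $\pi_-(s,\infty)$, and at most $\delta h_+$ of the mass $\pi_+(0,t]$.

\subsection{The outside}
Take a branch with one entrant, and call the frogs that reach its sink \emph{targets}. Let $v$ lie $N$ levels below its top. Using only black frogs, the part of the branch outside the subtree at $v$ acts as a special direction of the star at $v$. We call it the \emph{outside}. It releases some frogs at the start, due to the entrant, and more in response to frogs sent to it. Let $Y_O$ be its value of $Y$.

Let $\Hh_k$ be the set of targets reached from the $k$th frog sent to the outside, but not from the entrant, by chains that avoid $v$. We set $\Hh_k=\emptyset$ if $v$ is never reached. For $N=0$, the outside releases only the entrant, and $\Hh_k$ consists of the $k$th frog itself. The first part of Fact~\ref{fact:exch} applies to the outside too. Define
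\[
r_N=d^N\E|\Hh_1|.
\]

\begin{lemma}\label{lem:outside}
For all $N$, we have $0<r_N<\infty$ and
\[
d^N\E\bigl[|\Hh_1|e^{\sqrt{Y_O}}\bigr]\leq d^{o(1)}r_N,\qquad d^N\E|\Hh_1\cap\Hh_2|\leq\delta r_N.
\]
\end{lemma}
\begin{proof}
Let $W_N$ denote the first of the two quantities. The case $N=0$ is clear. The outside of a child $x$ of $v$ is the star at $v$ in which $x$ is the sink, the outside of $v$ is special, and the frogs from $x$ are the entrants. The new $Y_O$ is the $Y'$ of this star.

A target in the new set $\Hh_1$ lies in an old set $\Hh_k$ with $k\leq M$, and it is reached by a reduced chain from entrant $1$. So a tame star has a singular step. Summing over $k$ as in the last proof gives
\[
W_{N+1}\leq d^{o(1)}r_N+d^{-2}W_N.
\]
A target in the new set $\Hh_1\cap\Hh_2$ requires two singular steps. So the second quantity at level $N+1$ is at most $d^{-1+o(1)}r_N+d^{-2}W_N$.

If $W_N\leq d^{o(1)}r_N$, then outsides with $Y_O\leq L^2$ carry at least half of $r_N$. Apply Lemma~\ref{lem:tame}(c) with entrant $1$ as the source. On that event, the new $\Hh_1$ contains the old one. Hence $r_{N+1}\geq cr_N$, and the lemma follows by induction.
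\end{proof}

\subsection{Pairs of subtrees}
Consider the star at $v$ with enlarged boxes at the children and the outside as the parent direction. For a function $X$ of the configuration and a target $f$, let
\[
\Q_N[X]=d^N\,\E\sum_fX(f),
\]
summed over the targets that are reached through this star and cannot be reached without it. This defines a measure $\Q_N$.

For a set $A$ of children, let $\Theta_A$ be the least cost of a chain to the target. Here only steps taken within the subtrees at $A$ have a cost, namely one each, and only red frogs born in those subtrees may be used. Define $\Theta_v$ in the same way for the whole subtree at $v$. We abbreviate $\Theta_{\{x\}}$ and $\Theta_{\{x,y\}}$ to $\Theta_x$ and $\Theta_{xy}$. Note that $\Theta_\emptyset\in\{0,\infty\}$. Below, these costs matter only up to time $t$, so they can be computed in the star.

For a child $x$, let $S_x=M(1+T_x)$, where $T_x$ is the longest time of an ideal excursion available to the frogs sent to $x$, or zero if there is none. Then $S_x$ bounds the time that a reduced chain spends on ideal excursions into $x$. We call $x$ enhanced if one of the frogs sent to it is. A \emph{defect} of $x$ is either an event $\{S_x>s\}$ with $s\leq t$, which we give \emph{weight} $\bar u(s)$, or the event that $x$ is enhanced, which we give weight $h_+$.

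\begin{lemma}\label{lem:crude}
Prescribe defects for at most three distinct children. The $\Q_N$-measure of their intersection is at most $K_dr_N$ times the product of their weights. If we also require a red native at $v$, the bound gains a factor $\epsilon$. If we restrict to stars that are not tame, with these children and the outside special, then $K_d$ may be replaced by a negligible quantity.
\end{lemma}
\begin{proof}
On $\{M=m\}$, the target lies in $\Hh_k$ for some $k\leq m$, and each defect is caused by one of the first $m$ entrants of its child. This entrant is enhanced or $(s/2m)$-slow, unless $s\leq2m$, in which case $\bar u(s/2m)\geq1/2$. By Lemma~\ref{lem:tame}(b), given the special boxes, $\{M=m\}$ has probability at most $K_de^{-10\sqrt m}\prod e^{\sqrt Y}$, with the product over the special directions. The constant is negligible on stars that are not tame.

Take a union bound over the indices, move each to the front of its list, and apply Lemmas~\ref{lem:defect} and~\ref{lem:outside}. Since $\bar u(s/2m)\leq4m^2\bar u(s)$, the sum over $m$ converges. A red native is present with probability at most $\epsilon$, and conditioning on this adds at most one frog to the star.
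\end{proof}

For two children we need the exact constant. Make $x$, $y$, and the outside special. We say that $x$ and $y$ \emph{interact} unless $(\Theta_{xy},\Theta_y)=(\Theta_x,\Theta_\emptyset)$ or $(\Theta_{xy},\Theta_x)=(\Theta_y,\Theta_\emptyset)$. A \emph{route} is a sequence of ideal excursions through simple ordinary children not entered by the base, followed by one more step. For frogs $f$ of $x$ and $f'$ of $y$, we define two configurations.
\begin{description}
\item[Series] The base enters $x$ but not $y$. There is a route from $f$ to $y$ and a route from $f'$ to the parent.
\item[Parallel] The base enters $x$ and $y$. Routes from $f$ and $f'$ lead to a common simple ordinary child not entered by the base, and there is a route from an ideal frog of that child to the parent.
\end{description}
There is also a series configuration with $x$ and $y$ exchanged. A configuration is \emph{clean} for a target if the star is tame, $x$ and $y$ are simple, there are only two singular steps, and the final frog's index is the only $k\leq L$ for which $\Hh_k$ contains the target. Let $T,T^0$ be the times of $f$ and let $T',T'^0$ be those of $f'$. In a clean series configuration,
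\[
\Theta_{xy}=T+T',\quad\Theta_x=T+T'^0,\quad\Theta_y=T^0+T',\quad\Theta_\emptyset=T^0+T'^0.
\]
In a clean parallel configuration, the same holds with minima in place of sums. Let $B=1/(e-1)$.

\begin{lemma}\label{lem:pair}
\begin{enumerate}[(a)]
\item Prescribe defects for $x$ and $y$. The $\Q_N$-measure of the event that both occur, that $x$ and $y$ interact, and that there is no clean configuration is at most $\delta d^{-2}r_N$ times the product of the weights.
\item Condition on simple boxes with $Y\leq L^2$ at $x$ and $y$, and fix frogs $f,f'$ in them. The clean series and clean parallel configurations for $(f,f')$ each have measure $(1+O(\delta))Bd^{-2}r_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), Lemma~\ref{lem:crude} lets us assume that the star is tame. A union bound over the indices then costs only $d^{o(1)}$. If $x$ and $y$ interact, each has a frog on a reduced chain to the target, so there are two singular steps. These have probability at most $d^{-2+o(1)}$. We gain a further factor $\delta$ if there is a third singular step, if $x$ or $y$ is not simple (Lemma~\ref{lem:defect} and Fact~\ref{fact:exch}), or if the target lies in two of $\Hh_1,\dots,\Hh_L$ (Lemma~\ref{lem:outside}).

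In the remaining case, one of the two singular steps is the step to the parent that yields the target. Frogs from both $x$ and $y$ must lead to it. So the other singular step either goes from the cascade of a frog of one of these children to the other child, or is a collision of their cascades. No singular step is left to activate the first child in the former case, or either child in the latter, so the base must do it. If the base entered any later child along these paths, it would bypass $x$ or $y$, and they would not interact. Hence the configuration is clean.

For (b), condition on the ordinary boxes. Outside a negligible event, the numbers of ideal frogs in the simple ones are at most $2L$ and sum to $(1+O(\delta))d$. We sum over the possible systems of routes, using $k$ children in all. For prescribed route lengths, the expected number of systems whose frogs choose the right directions is $(1+O(\delta))^{k+1}d^{-2}$, in both the series and the parallel case.

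The base has $(1+O(\delta))d$ frogs, except with negligible probability. So it avoids the $k$ children with probability $(1+O(\delta))^ke^{-k}$, up to a negligible error. Its required behavior at $x$ and $y$ contributes a further factor $(1-e^{-1})e^{-1}$ in series and $(1-e^{-1})^2$ in parallel. Only $k\leq d^{o(1)}$ can occur in a tame star, and the systems with $k>\frac14\log d$ make up a fraction $O(\delta)$ of the total. For a shorter system, conditioning on the behavior of the base raises probabilities by a factor at most $d^{1/2}$. So if $Y_O\leq L^2$, a third singular step or a star that is not tame has conditional probability $O(\delta)$.

Summing over the length of a route gives a factor $\sum_ke^{-k}=(1-e^{-1})^{-1}$. There are two routes in series. In parallel there are three routes and the common child. The two probabilities are therefore $(1+O(\delta))d^{-2}$ times
\[
\frac{(1-e^{-1})e^{-1}}{(1-e^{-1})^2}=B\qquad\text{and}\qquad\frac{(1-e^{-1})^2e^{-1}}{(1-e^{-1})^3}=B.
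\]

Finally, send the frogs of the base first and those of the configuration next. The index of the final frog is then determined independently of the outside. By Lemma~\ref{lem:outside}, for each $k\leq L$, the targets that lie in $\Hh_k$ and in no other of $\Hh_1,\dots,\Hh_L$, with $Y_O\leq L^2$, have total weight $(1+O(\delta))r_N$.
\end{proof}

Now average over the two boxes and sum over the $\binom d2$ pairs. By the remark after Lemma~\ref{lem:defect}, the times of $(f,f')$ have intensity $Br_N\,\pi_\pm\otimes\pi_\pm$ in clean series configurations and half of this in clean parallel ones. The errors are at most $\delta r_N$ times the weights of the corresponding defects.

\subsection{Passing delays up one level}
Let $\varphi$ be either the \emph{step} $\ind{\,\cdot>t}$ or the \emph{ramp} that rises linearly from $0$ at $(1-\rho)t$ to $1$ at $t$. Let $\psi=1-\varphi$, and define
\[
m_N^-=\Q_N[\varphi(\Theta_v);\Theta_\emptyset=0],\qquad m_N^+=\Q_N[\psi(\Theta_v);\Theta_\emptyset=\infty].
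\]
By Lemma~\ref{lem:crude}, $0\leq m_N^\pm\leq K_dr_N$. Each child of $v$ is a vertex at level $N+1$, so we have the exact identities
\begin{equation}\label{eq:law}
\begin{aligned}
m_N^--m_{N+1}^-&=\Q_N[X^-;\Theta_\emptyset=0],&X^-&=\varphi(\Theta_v)-\textstyle\sum_x\varphi(\Theta_x),\\
m_N^+-m_{N+1}^+&=\Q_N[X^+;\Theta_\emptyset=\infty],&X^+&=\psi(\Theta_v)-\textstyle\sum_x\psi(\Theta_x).
\end{aligned}
\end{equation}
Write $D_N^\pm=(m_N^\pm-m_{N+1}^\pm)/(Br_N)$.

\begin{prop}\label{prop:four}
Suppose that $h_-$ and $h_+$ are sufficiently small, depending on $d$. The following hold for all $N$.
\begin{enumerate}[(a)]
\item For the step, if $h_+\leq c_dh_-$, then
\[
D_N^-\geq\pi_-^2\{\rho t<r,s\leq t<r+s\}-\tfrac12u_-(t)^2-\delta h_-^2.
\]
\item For the ramp, if $\epsilon=0$ and $\beta=\alpha_1$, then
\[
D_N^-\leq I_\rho(\pi_-,t)-\tfrac12u_-(t)^2+\delta h_-^2.
\]
\item For the step, with no condition on $h_-$,
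\[
D_N^+\leq\pi_+^2\{r+s\leq t\}-\tfrac12u_+(t)^2+\delta h_+^2+K_d\epsilon.
\]
If $h_-=4u_-(t)$ is small and $h_+=u_+(t)\leq c_dh_-$, we may subtract $c_dh_+h_-$ from the right-hand side.
\item For the ramp, if $\beta=\alpha_1$, then
\[
D_N^+\geq\pi_+^2\{r+s\leq(1-\rho)t\}-\tfrac12u_+(t)^2-\delta h_+^2+c_d\epsilon-K_dh_+h_-.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Delta_{xy}=\varphi(\Theta_{xy})-\varphi(\Theta_x)-\varphi(\Theta_y)+\varphi(\Theta_\emptyset)$, which vanishes unless $x$ and $y$ interact. We will use that $\Theta_v\geq\Theta_A$ whenever there is no red native and $A$ contains all enhanced children. The smallness assumptions let us absorb terms such as $K_dh_\pm^3$ into $\delta h_\pm^2$.

(a) Call $x$ slow if $S_x>\rho t$. Consider the event that three children are slow, or that one is slow and there is a red native or a different enhanced child. By Lemma~\ref{lem:crude}, it has measure at most $K_dr_N(h_-^3+h_-h_+)$, so it may be ignored. If $\Theta_\emptyset=0$, then $\varphi(\Theta_x)=0$ unless $x$ is slow. Hence $X^-\geq0$ if at most one child is slow, and $X^-\geq\Delta_{xy}$ if exactly $x$ and $y$ are.

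By Lemma~\ref{lem:pair}, it remains to consider clean configurations of two ideal frogs, with times $r$ and $s$. In series, $\Delta_{xy}=\ind{r,s\leq t<r+s}-\ind{r,s>t}$. In parallel, $\Delta_{xy}=\ind{r,s>t}$. Both are nonnegative if $r\wedge s\leq\rho t$, so we may restrict to $r,s>\rho t$. Integrating with the weights $1$ and $1/2$ gives (a).

(b) Let $S_{(1)}\geq S_{(2)}\geq\cdots$ be the ordered values of $S_x$, and let $\Xi=X^--\sum_{\{x,y\}}\Delta_{xy}$. If all costs outside of two subtrees were zero, then $\Xi$ would vanish. Setting all costs to zero outside the two subtrees with largest $S_x$ changes each $\Theta$ by at most $K_dS_{(3)}$. Since the ramp is Lipschitz,
\[
|\Xi|\leq K_d\ind{S_{(1)}>t/K_d}\,\frac1t\int_0^t\ind{S_{(3)}>s}\,ds.
\]
By Lemma~\ref{lem:crude}, $\Q_N|\Xi|\leq K_dr_Nh_-\,t^{-1}\int_0^t\bar u^2\leq K_dr_Nh_-^3$, using $\alpha_1<1/2$.

If $S_x\geq S_y$, then $\Theta_x\leq\Theta_{xy}\leq\Theta_x+S_y\leq2S_x$ and $\Theta_y\leq S_y$. Thus
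\[
|\Delta_{xy}|\leq K\ind{S_x>t/4}\,\frac1t\int_0^t\ind{S_y>s}\,ds.
\]
So the errors in Lemma~\ref{lem:pair} total at most $\delta r_N\bar u(t/4)\,t^{-1}\int_0^t\bar u\leq\delta r_Nh_-^2$. The ramp is the average of the steps at $t'\in[(1-\rho)t,t]$. By the computation in (a), the main term is the average of $\pi_-^2\{r,s\leq t'<r+s\}-\frac12u_-(t')^2$. This proves (b).

(c) Let $A$ be the set of enhanced children. Red natives contribute at most $K_dr_N\epsilon$, and $|A|\geq3$ contributes at most $K_dr_Nh_+^3$. Otherwise, $X^+\leq0$ if $|A|\leq1$, and $X^+\leq-\Delta_{xy}$ if $A=\{x,y\}$. In a clean configuration of two frogs that are not ideal, $-\Delta_{xy}$ equals $\ind{r+s\leq t}$ in series and $-1$ in parallel. If exactly one of the frogs is ideal, then $-\Delta_{xy}\leq0$ in series, and $\Theta_\emptyset=0$ in parallel. Lemma~\ref{lem:pair} gives the first bound.

For the improvement, fix $x$ and $y$. Consider the clean series configurations in which $f$ is not ideal, $f'$ is ideal with time greater than $t$, and $y$ is not enhanced. The last condition removes at most $d^{o(1)}h_+$ from the mass of $f'$, so these configurations have measure at least $c_dr_Nh_+h_-$. All but $K_dr_Nh_+^2h_-$ of this has $A=\{x\}$ and no red native. There $X^+=-1$, where before we used only $X^+\leq0$.

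(d) Suppose that $1\leq|A|\leq2$. Then $\Theta_v\leq\Theta_A+K_d\max_{w\notin A}S_w$. Replacing $\Theta_v$ by $\Theta_A$ therefore costs at most $K_dr_Nh_+\,t^{-1}\int_0^t\bar u\leq K_dr_Nh_+h_-$. After this replacement, $X^+$ is zero if $|A|=1$ and is $-\Delta_{xy}$ if $A=\{x,y\}$. The case $|A|\geq3$ is again of third order.

Clean series configurations with exactly one ideal frog have $-\Delta_{xy}=\psi(r+s)-\psi(r)$, where $s$ is the time of the ideal frog. They also cost at most $K_dr_Nh_+h_-$. With no ideal frog, $-\Delta_{xy}\geq\ind{r+s\leq(1-\rho)t}$ in series and $-\Delta_{xy}\geq-1$ in parallel.

If $A=\emptyset$, then $X^+\geq0$. Treat a red native as the source in Lemma~\ref{lem:tame}(c). On that event, the targets in $\Hh_1$ have $\Theta_\emptyset=\infty$ and $\Theta_v=1$. This has measure at least $c_dr_N\epsilon$, of which at most $K_dr_N\epsilon h_+$ has $A\neq\emptyset$. On the rest $X^+=1$, which completes (d).
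\end{proof}

\section{The critical exponents}\label{sec:exponents}

\subsection{The weights have an infinite sum}

\begin{lemma}\label{lem:diverge}
We have $\sum_Nr_N=\infty$. Consequently, $\inf_ND_N^\pm\leq0$. Also, $\sum_{s\geq0}u_-(s)=\infty$ when $\epsilon=0$.
\end{lemma}
\begin{proof}
Suppose that $\sum_Nr_N<\infty$, and let $\epsilon>0$ be small. By Lemma~\ref{lem:location}, there is a first integer $t$ with $u_+(t)>\epsilon^{3/4}$. By Lemma~\ref{lem:defect}, $u_+(t)\leq K_d\epsilon^{3/4}$. Proposition~\ref{prop:four}(c) then gives $D_N^+\leq K_d\epsilon$. Since $m_0^+=u_+(t)$ and $m_N^+\leq K_dr_N\to0$, we get $\epsilon^{3/4}\leq K_d\epsilon\sum_Nr_N$. This is false for small $\epsilon$.

If $\inf_ND_N^\pm$ were positive, then $m_N^\pm$ would eventually be negative.

Now let $\epsilon=0$, and use the true times without truncation. Every target counted by $\Q_N$ has $\Theta_v\geq1+\sum_x\Theta_x$. The total mass of $\Q_N$ is at least $cr_N$, since a native is sent to the parent with probability at least $c$. Hence $\Q_N[\Theta_v]\geq\Q_{N+1}[\Theta_v]+cr_N$. It follows that $\sum_su_-(s)=\Q_0[\Theta_v]=\infty$.
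\end{proof}

Call a time $t$ \emph{regular} if $u_-(s)\leq4u_-(t)(t/s)^2$ for all $s\leq t$.

\begin{prop}\label{prop:lower}
There exist $t_0,c_1,\kappa>0$, depending on $d$, such that the following holds for all small $\epsilon\geq0$. If $t\geq t_0$ and $u_+(t)\vee\epsilon^{3/4}\leq\kappa t^{-\alpha_2}$, then $t$ is regular and $u_-(t)\geq c_1t^{-\alpha_2}$.
\end{prop}
\begin{proof}
At $\epsilon=0$, the function $s^2u_-(s)$ is unbounded by Lemma~\ref{lem:diverge}. So there are arbitrarily large $t_0$ at which it nearly attains its running supremum. Choose $t_0\geq2/\rho$ such that $u_-(t_0/2)$ is small enough for Proposition~\ref{prop:four}, and such that for all small $\epsilon$,
\[
u_-(s)\leq2u_-(t_0)(t_0/s)^2\quad\text{for }s\leq t_0.
\]
Choose $c_1$ such that $u_-(s)\geq c_1s^{-\alpha_2}$ on $[1,t_0]$ for all small $\epsilon$. Then take $\kappa$ to be a sufficiently small multiple of $c_1$.

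The hypothesis at time $t$ implies the hypothesis at all earlier times. We may thus argue by induction. Assume that the lower bound holds on $[1,t)$ and, if $t\geq2t_0$, that $t/2$ is regular. Then \eqref{eq:profile} holds with $\beta=2$ and $h_-=2u_-(t/2)$, and our choice of $\kappa$ lets us take $h_+\leq c_dh_-$. By Proposition~\ref{prop:four}(a) and Lemma~\ref{lem:diverge},
\[
\bigl(u_-(t/2)-u_-(t)\bigr)^2\leq\tfrac12u_-(t)^2+\delta h_-^2.
\]
Hence $u_-(t/2)\leq2u_-(t)$, and so $t$ is regular.

Suppose that $t$ is the first time at which $u_-(t)<h:=c_1t^{-\alpha_2}$. Then Lemma~\ref{lem:power}(i) applies to $\pi_-$. Using Proposition~\ref{prop:four}(a) with $h_-=4u_-(t)$, we get $D_N^-\geq(c_0-\delta)h^2$ for all $N$. This contradicts Lemma~\ref{lem:diverge}.
\end{proof}

\subsection{The weights do not grow exponentially}

\begin{lemma}\label{lem:growth}
We have $\limsup_Nr_N^{1/N}\leq1$. Consequently, $\sup_ND_N^\pm\geq0$.
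\end{lemma}
\begin{proof}
Let $\epsilon=0$ and $t\geq t_0$, so that $t$ is regular, and use the step. Proposition~\ref{prop:four}(a) gives
\[
m_{N+1}^-\leq m_N^-+Kr_Nu_-(t)^2.
\]
By Lemma~\ref{lem:defect}, with probability at least $c_du_-(t)$, a given child $x$ is simple, has $Y\leq L^2$, and has an ideal frog with time greater than $t$. Take this frog as the source in Lemma~\ref{lem:tame}(c). On that event the targets in $\Hh_1$ have $\Theta_\emptyset=0$ and $\Theta_x>t$. Hence $m_{N+1}^-\geq c_dr_Nu_-(t)$.

Together these give $(1-K_du_-(t))m_{N+1}^-\leq m_N^-$, and therefore $\limsup r_N^{1/N}\leq(1-K_du_-(t))^{-1}$. Now let $t\to\infty$.

If $\sup_ND_N^\pm$ were negative, then $m_N^\pm\leq K_dr_N$ would give $m_{N+1}^\pm\geq(1+c')m_N^\pm$ for some $c'>0$, with $m_1^\pm>0$. Then $r_N$ would grow exponentially.
\end{proof}

\begin{prop}\label{prop:upper}
There is a constant $C$, depending on $d$, such that $u_-(s)\leq Cs^{-\alpha_1}$ for all $s>0$ and $\epsilon\geq0$.
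\end{prop}
\begin{proof}
By monotonicity we may take $\epsilon=0$. Choose $C$ so that the bound holds strictly on $(0,t_0]$. If it ever fails, let $t$ be the infimum of the times at which it does. Since $u_-$ is nonincreasing and right-continuous, $u_-(t)=Ct^{-\alpha_1}$. So \eqref{eq:profile} holds with $\beta=\alpha_1$ and $h_-=u_-(t)$. Lemma~\ref{lem:power}(ii) and Proposition~\ref{prop:four}(b) give $D_N^-\leq-(c_0-\delta)h_-^2$ for all $N$. This contradicts Lemma~\ref{lem:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Choose $\alpha_1$ and $\alpha_2$ within $\zeta/2$ of $a$. Transience is part of Lemma~\ref{lem:location}. View the root as a star with one frog and no natives, and let $V$ be its total number of frogs.

Suppose that $V\leq\log^2t$ and the root is visited after time $t$. Then one of the first $\log^2t$ entrants of some child is $(t/(2\log^2t))$-slow. As $V$ has an exponential tail, Proposition~\ref{prop:upper} gives the upper bound.

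For the lower bound, let $t\geq t_0$, so that $t$ is regular. By Lemma~\ref{lem:defect}, with probability at least $c_du_-(t)$ the initial frog is a $t$-slow entrant of a box with $Y\leq L^2$. With further probability at least $c_d$, the frogs it releases are sent to distinct other children with $F(1)=0$. The first child then receives no other entrant, so the root is visited after time $t$. Now apply Proposition~\ref{prop:lower}.
\end{proof}

\subsection{Leaving the plateau}

\begin{prop}\label{prop:plus}
There exist $\kappa_0,\kappa_1,\kappa_2,A>0$, depending on $d$, such that the following hold for all small $\epsilon>0$. Let $t_1=\kappa_1\epsilon^{-1/(2\alpha_2)}$ and $t_2=\epsilon^{-1/(2\alpha_1)}$.
\begin{enumerate}[(a)]
\item For $t\geq t_1$, we have $u_+(t)\leq A\sqrt\epsilon\,(t/t_1)^{\beta_2}$ as long as the right-hand side is at most $\kappa_0$.
\item For $t\geq t_2$, we have $u_+(t)\geq\kappa_2\sqrt\epsilon\,(t/t_2)^{\beta_1}$ as long as the right-hand side is at most $\kappa_0$.
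\end{enumerate}
\end{prop}
\begin{proof}
Take $\kappa_0$ so small that the bound $u_+(t+1)\leq K_dh_+$ keeps us within the range of Proposition~\ref{prop:four} below.

We first show that $u_+(t_1)\leq\sqrt\epsilon$. If not, let $t\leq t_1$ be the first integer with $u_+(t)>\sqrt\epsilon$. Then $u_+(t)\leq K_d\sqrt\epsilon$, and $t\geq t_0$ for small $\epsilon$. If $\kappa_1$ is small, Proposition~\ref{prop:lower} shows that $t$ is regular and $u_-(t)\geq c_1\kappa_1^{-\alpha_2}\sqrt\epsilon$. The improved form of Proposition~\ref{prop:four}(c) gives
\[
D_N^+\leq\bigl(K_d-c_dc_1\kappa_1^{-\alpha_2}\bigr)\epsilon\quad\text{for all }N.
\]
For small $\kappa_1$, this contradicts Lemma~\ref{lem:growth}.

Let $g(t)$ denote the bound in (a), and suppose that it first fails at $t$. For $s<t$, we have $u_+(s)\leq g(t)((s/t)^{\beta_2}+1/A)$. If $A\geq1/c_0$, then Lemma~\ref{lem:power}(iii) applies to $\pi_+$ with $h=g(t)<u_+(t)$. Proposition~\ref{prop:four}(c) with $h_+=u_+(t)$ now gives
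\[
D_N^+\leq-(c_0-\delta)u_+(t)^2+K_d\epsilon.
\]
Since $u_+(t)^2\geq A^2\epsilon$, this contradicts Lemma~\ref{lem:growth} for large $A$.

Now let $g(t)$ denote the bound in (b), and let $t$ be the infimum of the times at which it fails. Then $u_+(t)\leq g(t)$, and $u_+\geq g$ on $[t_2,t)$. Apply Proposition~\ref{prop:four}(d) with $h_+=g(t)$ and $h_-=Ct^{-\alpha_1}$. By Lemma~\ref{lem:diverge},
\begin{equation}\label{eq:last}
c_d\epsilon+\pi_+^2\{r+s\leq(1-\rho)t\}\leq(\tfrac12+\delta)g(t)^2+K_d\,g(t)\sqrt\epsilon\,(t_2/t)^{\alpha_1}.
\end{equation}

Choose $A'$ large, depending on $d$ but not on $\kappa_2$. If $t>A't_2$, then Lemma~\ref{lem:power}(iv) applies with $h=g(t)$. The left-hand side of \eqref{eq:last} is then at least $c_d\epsilon+(\frac12+c_0)g(t)^2$. Its last term is at most $K_dA'^{-\alpha_1}(g(t)^2+\epsilon)$, so \eqref{eq:last} is false. If $t\leq A't_2$, then $g(t)\leq\kappa_2A'\sqrt\epsilon$, and \eqref{eq:last} is false for small $\kappa_2$.
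\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Choose the exponents so that
\[
\gamma-\zeta<\frac1{2\alpha_2}+\frac1{2\beta_2}\qquad\text{and}\qquad\frac1{2\alpha_1}+\frac1{2\beta_1}<\gamma+\zeta.
\]
Couple the process with the critical one formed by its black frogs. Call a visit to the root \emph{new} if the critical process never makes it. Let $t_-=\epsilon^{-\gamma+\zeta}$. By Proposition~\ref{prop:plus}(a), $u_+(t_-)\to0$.

View the root as a star with enlarged boxes at horizon $t_-$. These boxes are admissible, so the number of frogs in the star is tight as $\epsilon\to0$. Each entrant of each child is enhanced with probability at most $u_+(t_-)$. Thus, with probability tending to one, there is no new visit by time $t_-$. Every visit that is not new occurs no later than it does in the critical process, which is transient. This proves the first claim.

Let $t$ be the first integer with $u_+(t)\geq\kappa_0$. By Proposition~\ref{prop:plus}(b), $t+1\leq\epsilon^{-\gamma-\zeta}$ for small $\epsilon$, and by Lemma~\ref{lem:defect}, $u_+(t)\leq1/20$. The same lemma shows that with probability at least $c_d$, the initial frog is an enhanced entrant of a box with $Y\leq L^2$. With further probability at least $c_d$, the frogs it releases are sent to distinct other children with $F(1)=0$. There is then a new visit by time $t+1$. Except with probability tending to zero, this visit comes after $t_-$, which proves the second claim.
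\end{proof}

\end{document}
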